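\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,paralist}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\et}{\textit{\'et}}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cI}{\mathscr I}
\newcommand{\cO}{\mathscr O}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cS}{\mathscr S}
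\newcommand{\cT}{\mathscr T}
\newcommand{\cU}{\mathscr U}
\newcommand{\cV}{\mathscr V}
\newcommand{\cX}{\mathscr X}
\newcommand{\cY}{\mathscr Y}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Constructibility of tame direct images]{Constructibility of tame direct images for discretely ringed adic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define constructible sheaves for the tame topology on a discretely ringed adic space.
For $p$-power torsion in specialization characteristic~$p$, we show that they are preserved by higher direct images along proper morphisms over an arbitrary base, and along all morphisms of varieties over a field.
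The coefficients may be wildly ramified.
As a consequence, Deligne's finiteness theorems for direct images over a field and for nearby cycles have tame versions for torsion that is not invertible.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\colon X\to S$ be a morphism of varieties and $F$ a constructible étale sheaf on~$X$.
The sheaves $R^if_*F$ are constructible if $f$ is proper (\cite{SGA4}, XIV), and for all~$f$ if the torsion of~$F$ is invertible (\cite{Del77}).
For $p$-torsion in characteristic~$p$ the second statement already fails for the affine line.
The tame site $\cX_t$ of \cite{Hue21} was designed to remove such defects.
In \cite{Hue25} Hübner proves tame proper base change along locally closed immersions.
In the étale theory base change is the first step towards the finiteness theorems, and our aim is to prove these theorems for the tame topology.

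We fix a prime~$p$ and put $\Lambda=\Z/p^n$.
Our sheaves live on the site $\cX_T$ whose objects are \emph{all} étale $\cX$-spaces and whose coverings are the tame ones.
Its cohomology is the cohomology of~$\cX_t$.
A \emph{$p$-sheaf} is a sheaf of $\Lambda$-modules on~$\cX_T$ that vanishes where the specialization characteristic is not~$p$; in characteristic~$p$ this is no condition.
It is \emph{constructible} if it is finitely presented.
Every constructible étale sheaf of $\Lambda$-modules on~$X$, however ramified, gives such a sheaf on $\Spa(X,R^+)$.

\begin{theorem}\label{thmA}
Let $(R,R^+)$ be a Huber pair with the discrete topology and $X$ a proper $R$-scheme of finite presentation.
Consider
\[
 f\colon \cX=\Spa(X,R^+)\longrightarrow \cS=\Spa(R,R^+).
\]
For every constructible $p$-sheaf $\cF$ on~$\cX_T$ the sheaves $R^if_*\cF$ are constructible.
Their formation commutes with every base change $(R,R^+)\to(R',R'^+)$.
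\end{theorem}

\begin{theorem}\label{thmB}
Let $k$ be a field, $k^+\subseteq k$ a subring, and $f\colon X\to X'$ a morphism of separated $k$-schemes of finite type.
Then the higher direct images along $\Spa(X,k^+)\to\Spa(X',k^+)$ preserve constructible $p$-sheaves.
\end{theorem}

The following consequence involves only the usual tame site and the usual notion of constructibility.

\begin{theorem}\label{thmC}
Let $(k,k^+)$ be a valued field of specialization characteristic~$p$, let $S$ be a $k^+$-scheme of finite type, and let $X\to S_k$ be separated and of finite type.
For every constructible sheaf $F$ of $\Lambda$-modules on~$X_\et$, the sheaf on $S_\et$ associated with
\[
 U\longmapsto H^i(\Spa(X\times_SU,U)_t,F)
\]
has constructible restriction to the closed fiber of~$S$.
\end{theorem}

For the trivial valuation the closed fiber is all of~$S$, and we get Deligne's theorem with the invertibility hypothesis traded for tameness.
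For a nontrivial valuation, of any rank and in equal or mixed characteristic, we get the constructibility of nearby cycles for the tame topology.

The definition of constructibility needs an explanation, because the obvious one does not work.
Let $k$ be algebraically closed of characteristic~$p$ and let $f$ be the covering $z^p-z=x$ of $\Spa(\A^2_k,k)$, with coordinates $x,y$.
It is wild at the valuation $v$ given by the order along $x=\infty$, so the tame stalk of $f_*\F_p$ at~$v$ has dimension one.
For $c\in k$ let $v_c$ be the point $w=\infty$ of the curve
\[
 x=w^p-w,\qquad y=c+1/w.
\]
The covering splits at~$v_c$, so there the stalk has dimension~$p$.
For a nonzero polynomial~$g$ we have $v_c(g)=p\,v(g)$ for almost all~$c$.
Hence a constructible set containing~$v$ contains almost all~$v_c$, and $f_*\F_p$ is not locally constant on the members of any finite constructible partition.
We therefore have to allow wild loci as strata.
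The site $\cX_T$ does this automatically: its constructible sheaves are given, on finitely many constructible strata, by coefficient systems in the sense of Bredon evaluated on wild inertia groups.

The price is that we have to compute the cohomology of wild loci, which are in general not constructible.
Here is the strategy.
A dévissage (Proposition~\ref{devissage}) reduces us to the constant sheaf on the locus where a $p$-group acts with full inertia.
This is a fixed locus, and the coefficients are $p$-torsion, so Smith theory applies (Proposition~\ref{smith}).
It shows that if an adic space has the same cohomology as an equivariant model, then its wild loci have the same cohomology as the fixed loci on the model.
De Jong's pluri-nodal fibrations are such models (Proposition~\ref{nodal}).
On each wild stratum of the base the tame direct image thus becomes an étale direct image along a proper morphism of schemes (Proposition~\ref{key}).
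For Theorem~\ref{thmB} we apply Smith theory once more, this time to a purity statement.

The site $\cX_T$ is not new in substance.
It is the adic form of the site of Merici, Rülling and Saito \cite{MRS26}, and the idea of keeping all étale objects goes back to Hübner and Schmidt \cite{HS21}.
For constant coefficients on a smooth variety, finiteness of tame cohomology follows from the purity theorem of \cite{Hue21}, which assumes resolution of singularities.
Proofs of resolution in positive characteristic have recently been announced (see \cite{JS}).
We do not use them, and our concern is with families, arbitrary bases and wild coefficients.
Finiteness results for tame fundamental groups of rigid spaces are in \cite{AHLS26}, and wild loci are studied in \cite{HT26}.
The exact sequences in Section~\ref{sectSmith} are the classical ones of Smith (\cite{Bre72}, Chapter~III); for varieties, Smith theory and coefficient systems appear in \cite{Sym04}.
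Berkovich used equivariant pluri-nodal fibrations and their quotients in a similar way to study the topology of analytic spaces \cite{Ber99}.

\section{Setup and notation}

All schemes are quasi-compact and quasi-separated, and all Huber pairs are discrete.
For a morphism $X\to S$ we have the adic space $\Spa(X,S)$ of \cite{Tem11}, written $\Spa(X,R^+)$ if $S=\Spec R^+$.
It does not change if we replace $S$ by a separated, universally closed $S$-scheme through which $X\to S$ factors.
All center maps $\Spa(X,S)\to S$ are called~$\varphi$.
The \emph{tube} of $Z\subseteq S$ is $\tube Z=\varphi^{-1}(Z)$.
The \emph{specialization field} of a point $x$ is the residue field of~$k(x)^+$.
It has characteristic~$p$ exactly on the closed subset $\tube{V(p)}$, which we call the \emph{$p$-locus}.
By \cite{Hu96}, Corollary~1.7.3, an étale space over $\Spa(X,R^+)$ is locally of the form
\begin{equation}\label{basic}
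 \{|g_1|,\dots,|g_r|\le1\}\subseteq\Spa(U',R^+)
\end{equation}
with $U'$ affine and étale over~$X$ and $g_i\in\cO(U')$.

\subsection{The site}

\begin{definition}
The objects of the site $\cX_T$ are the étale $\cX$-spaces.
A family $(\cU_j\to\cU)$ is a covering if every point of~$\cU$ has a preimage in some~$\cU_j$ with tamely ramified residue field extension.
\end{definition}

A valued field $(K,K^+)$ is \emph{tamely closed} if it is henselian and has no nontrivial tame extension.
Its specialization field is then separably closed, and its algebraic extensions are tamely closed.
In specialization characteristic~$p$ its absolute Galois group is a pro-$p$-group.
A \emph{tame point} of~$\cX$ is a morphism $\xi\colon\Spa(K,K^+)\to\cX$ with $(K,K^+)$ tamely closed.
We say that $\xi$ lies in a subset of~$\cX$ if the image $x$ of its closed point does.
A family is a covering if and only if every tame point lifts to one of its members.
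Hence the tame points define a conservative family of stalk functors $\cF\mapsto\cF_\xi$.

Replacing $K$ by the separable closure $K_0$ of $k(x)$ in~$K$ does not change the stalk functor.
We call $\xi$ \emph{algebraic} if $K=K_0$.
The colimit $(A,A^+)$ over the affinoid étale neighborhoods of~$\xi$ is the \emph{localization} at~$\xi$.
The ring $A$ is henselian local with residue field~$K_0$.
The ring $A^+$ is the preimage of~$K_0^+$ and is strictly henselian.

For a locally closed subset $\cZ$ we write $\cF_\cZ$ for the restriction of~$\cF$ to~$\cZ$, extended by zero.
The center map is a morphism of sites $\Spa(X,S)_T\to S_\et$, via $U\mapsto\Spa(X\times_SU,U)$.

\begin{lemma}\label{site}
Let $\cX=\Spa(X,S)$.
\begin{enumerate}[(i)]
\item The topos of $\cX_T$ is coherent, and quasi-compact, quasi-separated étale $\cX$-spaces are coherent objects.
\item Restriction from $\cX_T$ to $\cX_t$ is exact and preserves cohomology.
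\item Let $(A,A^+)=\colim(A_j,A_j^+)$ be a filtered colimit, $X$ an $A_0$-scheme and $\cF$ an abelian sheaf on $\Spa(X,A_0^+)_T$. Then
\[
 H^i(\Spa(X_A,A^+),\cF)=\colim_j H^i(\Spa(X_{A_j},A_j^+),\cF).
\]
\item A universal homeomorphism $X'\to X$ induces an equivalence of topoi.
\end{enumerate}
\end{lemma}

\begin{proof}
The tame locus of an étale morphism is open (\cite{Hue21}, Corollary~4.4).
So every covering of~$\cU$ is refined by a covering in~$\cU_t$, which can be taken finite and affinoid if $\cU$ is quasi-compact.
This gives (i) and the exactness in~(ii).
The restriction of an injective sheaf has no higher \v Cech cohomology, which finishes~(ii).

For (iii), objects of the form \eqref{basic} and their morphisms descend to a finite level.
By \cite{SGA4}, VI~8.7 it remains to descend the property of being a covering.
At each level the points without a tame preimage form a closed set, and these sets map to each other.
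If none of them is empty, compactness in the constructible topology gives a compatible family of such points.
The tame closure of a union of valued fields is the union of the tame closures, so the limit point has no tame preimage either.

In (iv) the étale schemes over $X$ and~$X'$ correspond to each other and have homeomorphic adic spaces.
Tameness is not affected by purely inseparable extensions.
\end{proof}

\subsection{Comparison with models}

Recall that an \emph{$X$-modification} of~$S$ is a proper $S$-scheme~$Y$ with a schematically dominant $S$-morphism $X\to Y$.
We use the following three results.
\begin{enumerate}[(H1)]
\item For a proper morphism of discretely ringed pseudoadic spaces of specialization characteristic~$p$, the higher direct images of $p$-power torsion sheaves on the tame site commute with base change along locally closed immersions (\cite{Hue25}, Theorem~1.1).
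\item For separated $X\to S$, the projection $\pi$ from the strongly étale topos of $\Spa(X,S)$ to the limit of the étale topoi of all $X$-modifications has a section~$\iota$, and $R\pi_*=\iota^*$ (\cite{Hue25}, Lemma~4.4 and Proposition~5.6; compare \cite{MRS26}, Theorem~1).
\item In specialization characteristic~$p$, the projection $\nu$ from the tame to the strongly étale site has no higher direct images on $p$-power torsion sheaves (\cite{Hue21}, Proposition~8.5).
\end{enumerate}
The reason for (H3) is that the stalks of $R^j\nu_*\cF$ are the cohomology groups of tame inertia groups with values in the stalks of~$\cF$.

\begin{proposition}\label{models}
\leavevmode
\begin{enumerate}[(i)]
\item Let $f\colon X\to S$ be a proper morphism of schemes over~$S^+$ and $\cF$ a $p$-sheaf on $\cX=\Spa(X,S^+)$.
For a tame point $\xi$ of $\Spa(S,S^+)$ put $\cX_\xi=\Spa(X_K,K^+)$.
If $\xi$ is algebraic, then $(R^if_*\cF)_\xi=H^i(\cX_\xi,\cF)$.
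\end{enumerate}
Now let $X\to S$ be separated and $\cX=\Spa(X,S)$.
\begin{enumerate}[(i)]\setcounter{enumi}{1}
\item For a sheaf $E$ of $\Lambda$-modules on $S_\et$ supported on~$V(p)$ we have $H^i(\cX,\varphi^*E)=\colim_YH^i(Y,E|_Y)$, where $Y$ runs through the $X$-modifications.
\item For a closed subset $Z\subseteq S$ and any sheaf of $\Lambda$-modules~$\cF$ we have $(R\varphi_*\cF)_Z=R\varphi_*(\cF_{\tube Z})$.
In particular, if $S$ is strictly local with closed point~$s$, then $H^i(\cX,\cF)=H^i(\cX,\cF_{\tube s})$.
\item If $S$ is strictly local and the closed fibers of all $X$-modifications have dimension at most~$m$, then $p$-sheaves on~$\cX$ have no cohomology above degree~$2m$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{site} we may compute on the tame sites.
In (i) the stalk is $H^i(\Spa(X_A,A^+),\cF)$ for the localization $(A,A^+)$ at~$\xi$.
By (H1), applied to the $p$-loci, this group and $H^i(\cX_\xi,\cF)$ both equal the cohomology of the fiber over the closed point.
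The two sheaves on this fiber agree, because a closed immersion does not change residue fields.

Assertion (ii) follows from (H2) and (H3), as $R\pi_*\pi^*=\iota^*\pi^*$ is the identity.
For (iii) suppose that $\cF$ vanishes on~$\tube Z$.
Then so do the $R^j\nu_*\cF$, and the sheaves $\iota^*R^j\nu_*\cF$ vanish over~$Z$.
By proper base change for the modifications, $R\varphi_*\cF$ vanishes on~$Z$.
This implies (iii).
Assertion (iv) follows from (H2), (H3) and proper base change in the same way.
\end{proof}

\begin{corollary}\label{finite}
Let $\pi\colon X'\to X$ be finite and $\cF$ a $p$-sheaf on $\Spa(X',S)$.
Then $R\pi_*\cF=\pi_*\cF$, and for every tame point~$\xi$ we have $(\pi_*\cF)_\xi=\bigoplus_{\xi'}\cF_{\xi'}$, where $\xi'$ runs through the points of the fiber $X'_\xi=X'\times_X\Spec K$.
In particular $\pi_*$ commutes with base change.
\end{corollary}

\begin{proof}
For algebraic $\xi$ this is Proposition~\ref{models}(i).
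Since $K_0$ is separably closed in~$K$, the points of the fibers over $K_0$ and over~$K$ correspond to each other and define the same stalk functors.
\end{proof}

\section{Constructible sheaves}

\subsection{Definition and first properties}

Let $\cX=\Spa(X,R^+)$.
We write $\Lambda[\cU]$ for the free sheaf of $\Lambda$-modules on an object $\cU$ of~$\cX_T$.

\begin{definition}
A sheaf of $\Lambda$-modules on $\cX_T$ is \emph{constructible} if it is the cokernel of a map $\Lambda[\cU_1]\to\Lambda[\cU_0]$ with $\cU_0$ and $\cU_1$ quasi-compact and quasi-separated.
\end{definition}

Constructibility is preserved by pullback, by tensor products, and by extension by zero from a quasi-compact open.
In the situation of Lemma~\ref{site}(iii), a constructible sheaf descends to a finite level.

\begin{lemma}\label{abelian}
A sheaf of $\Lambda$-modules is constructible if and only if its underlying sheaf of sets is a coherent object.
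Constructible sheaves are stable under kernels, cokernels and extensions.
\end{lemma}

\begin{proof}
Coherent objects of a coherent topos are stable under finite limits, finite sums, images, and quotients by quasi-compact equivalence relations (\cite{SGA4}, VI~1 and~2).
Let $N$ bound the geometric fibers of $\cU\to\cX$.
The map $\coprod_{m\le N}\Lambda^m\times\cU^m\to\Lambda[\cU]$ is surjective.
Whether two formal sums agree depends only on which of their entries coincide, so the induced equivalence relation is a finite union of partial diagonals.
Hence $\Lambda[\cU]$ is coherent, and so is every constructible sheaf.
Conversely, a coherent sheaf is a quotient of some $\Lambda[\cU_0]$ with coherent kernel, so it is constructible.

This settles kernels and cokernels.
An extension $\cF$ of a constructible $\cF''$ by a constructible~$\cF'$ is a quotient of some $\Lambda[\cU]$.
The kernel is also the kernel of $\ker(\Lambda[\cU]\to\cF'')\to\cF'$, hence constructible.
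\end{proof}

A \emph{closed condition} on~$\cX$ is the class $W$ of all tame points that do not lift to a given quasi-compact, quasi-separated étale $\cU\to\cX$.
The constructible sheaf $\Lambda_W=\coker(\Lambda[\cU]\to\Lambda)$ has stalk $\Lambda$ on~$W$ and zero elsewhere.
We put $\cF_W=\cF\otimes\Lambda_W$.

\begin{lemma}\label{criterion}
Let $g_j\colon\cX_j\to\cX$ be finitely many morphisms and $W_j$ closed conditions on the~$\cX_j$, such that every tame point of~$\cX$ lifts to a point of some~$W_j$.
If all $(g_j^*\cF)_{W_j}$ are constructible, then $\cF$ is constructible.
\end{lemma}

\begin{proof}
The functor $\Phi(\cF)=((g_j^*\cF)_{W_j})_j$ is exact and conservative, commutes with colimits, and preserves constructibility.
Write $\cF$ as the union of its finitely generated subsheaves.
One of them has the same image under~$\Phi$ as~$\cF$, hence equals~$\cF$.
The same argument shows that the kernel of a surjection $\Lambda[\cU]\to\cF$ is finitely generated.
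\end{proof}

In particular, direct images along finitely presented closed immersions of schemes preserve constructible $p$-sheaves.

\subsection{Coefficient systems}

A \emph{coefficient system} for a finite group $D$ is a contravariant functor $M$ from transitive $D$-sets to finite $\Lambda$-modules.
Let $V\to X$ be a $D$-torsor and $\cV=\Spa(V,R^+)$.
The functor $O\mapsto(\cV\times O)/D$ on finite $D$-sets preserves finite limits and sums.
It therefore defines a morphism from the topos of~$\cX_T$ to the topos of presheaves on transitive $D$-sets.
We write $\widetilde M$ for the pullback of~$M$.
Its stalks are
\[
 \widetilde M_\xi=M(\pi_0(V_\xi)).
\]

\begin{example}\label{etale}
A sheaf $F$ on $X_\et$ gives the sheaf $\Spa(B,B^+)\mapsto F(\Spec B)$ on~$\cX_T$, which we also call~$F$.
Its stalk at~$\xi$ is $F(\Spec K)$, so the construction commutes with pullback.
If $F$ is locally constant and given by a finite $D$-module~$N$, we obtain $\widetilde M$ for $M(D/H)=N^H$.
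This sheaf is constructible since $M$ is finitely presented.
By Lemma~\ref{criterion}, every constructible $F$ gives a constructible sheaf on~$\cX_T$.
Its restriction to the $p$-locus is a constructible $p$-sheaf.
\end{example}

Next let a finite group $H$ act on a noetherian scheme~$Y$, with finite quotient map $Y\to Y/H$.
Let $W_H$ be the class of tame points $\eta$ of $\Spa(Y/H,R^+)$ for which the fiber $Y_\eta$ is connected.
This is a closed condition.
Indeed, for a proper subgroup $H'\subset H$ let $Y'\subseteq Y$ be the open set of points whose inertia group lies in~$H'$.
Then $Y'/H'$ is étale over $Y/H$ (\cite{SGA1}, V~2.2), and $Y_\eta$ is disconnected if and only if $\eta$ lifts to one of these schemes; take for $H'$ the stabilizer of a point of~$Y_\eta$.

Suppose for the rest of the section that $R^+$ is a finitely generated ring.

\begin{definition}
Let a finite $p$-group $H$ act on a projective $R^+$-scheme~$\bar Y$ and let $T\subseteq V(p)\subseteq\bar Y$ be closed and $H$-stable.
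The \emph{standard sheaf} $\Lambda_{T,H}$ on $\Spa(\bar Y/H,R^+)$ is $(\Lambda_{W_H})_{\tube{T/H}}$.
We use the same name for its pullbacks.
\end{definition}

A \emph{Galois alteration} of an integral projective $R^+$-scheme $\bar X$ is a projective alteration $\bar Y\to\bar X$ with a faithful action of a finite group $G$ over~$\bar X$, such that $k(\bar Y)^G$ is purely inseparable over~$k(\bar X)$.
For $H\subseteq G$ we write $\pi_H\colon\bar Y/H\to\bar X$.
A class of sheaves is \emph{saturated} if it is stable under finite sums and extensions and contains every sheaf that has a right resolution, possibly infinite, by members of the class.

\begin{proposition}\label{devissage}
Let $X\subseteq\bar X$ be a dense open and $\cF$ a constructible $p$-sheaf on $\Spa(X,R^+)$.
There are a finite Galois extension $E/k(\bar X)$ and a finite Galois stable set $\Sigma\subset E$ with the following property.
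Let $(\bar Y,G)$ be a Galois alteration with $E\subseteq k(\bar Y)$ on which every $g\in\Sigma$ defines a morphism to~$\PP^1$.
Then for every sufficiently small dense open $U\subseteq X$, the sheaf $\cF|_U$ lies in the saturated class generated by the sheaves
\[
 (\pi_{H*}\Lambda_{T,H})|_U ,
\]
where $H\subseteq G$ is a $p$-group and $T\subseteq V(p)\subseteq\bar Y$ is closed and $H$-stable.
\end{proposition}

\begin{proof}
A section of $\Lambda[\cU]$ is locally a linear combination of sections of~$\cU$.
So $\cF$ has a presentation by finitely many $\Lambda[\cU]$ with $\cU\subseteq\Spa(U',R^+)$ as in \eqref{basic}, in which the maps are linear combinations of morphisms of affinoids.
Let $E$ split the generic fibers of all the~$U'$.
Let $\Sigma$ consist of the images of all the functions $g_i$ under all $X$-morphisms $\Spec E\to U'$.

Given $(\bar Y,G)$, we take $U$ so small that $G$ acts freely on its preimage~$V$, that $V/G\to U$ is a universal homeomorphism, and that $V$ splits the~$U'$.
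By Lemma~\ref{site}(iv) we may identify $U$ with~$V/G$.
Over~$U$ each $U'$ then has the form $(V\times O)/G$ for a finite $G$-set~$O$.

For $J\subseteq\Sigma$ let $T_J$ be the locally closed subset of $V(p)\subseteq\bar Y$ on which exactly the functions in~$J$ take the value~$\infty$.
Its tube is the part of the $p$-locus on which $|g|>1$ holds exactly for $g\in J$.
Ordering by the size of~$J$, we get a finite filtration of $\cF|_U$ whose graded pieces are the sheaves $\cF_\cT$, with $\cT$ the image of some $\tube{T_J}$ in $\Spa(U,R^+)$.

Fix $J$ with $\cT\neq\varnothing$.
Let $D\subseteq G$ be its stabilizer, $q\colon V/D\to U$ the projection, and $\cT'\subseteq\Spa(V/D,R^+)$ the image of $\tube{T_J}$.
For a tame point $\xi$ in~$\cT$, the geometric points of $V_\xi$ lying in $\tube{T_J}$ form a single $D$-orbit.
It is Galois stable because $K$ is henselian.
So exactly one point of $(V/D)_\xi$ lies in~$\cT'$, and it is rational.
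Corollary~\ref{finite} gives $\cF_\cT=q_*((q^*\cF)_{\cT'})$.

Over $\cT'$ each $\cU$ of the presentation agrees with $(\cV\times O_J)/D$, where $O_J\subseteq O$ is the $D$-set of those sections that send none of the $g_i$ into~$J$.
Now $\Lambda[(\cV\times O_J)/D]$ is the sheaf of the coefficient system $\Lambda[\Map_D(-,O_J)]$.
Therefore $(q^*\cF)_{\cT'}=\widetilde M_{\cT'}$ for a coefficient system $M$ for~$D$.

For $H\subseteq D$ let $I_H$ be the coefficient system $O\mapsto\Lambda^{O^H}$.
Maps $M\to I_H$ correspond to linear forms on $M(D/H)$.
Hence every coefficient system embeds into a finite sum of such systems, and $M$ has a right resolution by finite sums of them.
The sheaf $\widetilde I_H$ is the direct image of $\Lambda_{W_H}$ along $V/H\to V/D$: both are quotients of the direct image of~$\Lambda$, and they have the same stalks.
It vanishes on the $p$-locus unless $H$ is a $p$-group.
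Finally, if $T$ is the closure of~$T_J$, then $(\Lambda_{W_H})_{\tube{T_J/H}}$ has the right resolution $\Lambda_{T,H}\to\Lambda_{T\smallsetminus T_J,H}$.
\end{proof}

\section{Smith theory for the wild locus}\label{sectSmith}

Let a finite $p$-group $G$ act on a separated morphism $Y\to\bar Y$.
We assume that both schemes are covered by stable affine opens and that $Y$ is noetherian and finite over~$Y/G$.
Put $\cY=\Spa(Y,\bar Y)$ and $\cY/H=\Spa(Y/H,\bar Y/H)$.
We also assume:
\begin{quote}
$(*)$ There is an $m$ such that for all $H\subseteq G$, the $p$-sheaves on $\cY/H$ and the sheaves of $\Lambda$-modules on $(\bar Y/H)_\et$ have no cohomology above degree~$m$.
\end{quote}
In this section we work on the usual tame sites.
A \emph{pair} $(\cZ,Z)$ consists of closed subsets $Z\subseteq V(p)\subseteq\bar Y$ and $\cZ\subseteq\tube Z$.
It is \emph{acyclic} if
\[
 H^i(Z,\F_p)\longrightarrow H^i(\cY,(\F_p)_\cZ)
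\]
is bijective for all~$i$.
The same then holds with coefficients in~$\Lambda$.

The inertia group $I_y$ of $y\in\cY$ consists of the elements that fix~$y$ and act trivially on its specialization field.
We write $\cZ^H$ and $Z^H$ for the sets of points whose inertia group contains~$H$.
Let $y$ lie in the $p$-locus, let $x$ be its image in $\cY/H$, and let $\eta$ be the tame closure of~$k(x)$.
Since $H$ is a $p$-group, its inertia is wild, and so
\begin{equation}\label{fiber}
 \pi_0(Y_\eta)\cong H/(H\cap I_y).
\end{equation}
Thus $y\in\cY^H$ if and only if $\eta\in W_H$.
In particular $\cZ^H$ is closed, and $(\cZ^H,Z^H)$ is again a pair.

\begin{proposition}\label{smith}
Let $(\cZ,Z)$ be a $G$-stable acyclic pair and $\cI$ a set of subgroups of~$G$ that is stable under conjugation.
Then the image of
\[
 \Big(\bigcup_{I\in\cI}\cZ^I,\ \bigcup_{I\in\cI}Z^I\Big)
\]
in $(\cY/G,\bar Y/G)$ is an acyclic pair.
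\end{proposition}

\begin{proof}
We first show that $(\cZ^G,Z^G)$ and the image of $(\cZ,Z)$ are acyclic.
Suppose that $G=\langle\sigma\rangle$ has order~$p$.
Let $\pi\colon\cY\to\cY/G$ be the projection and put
\[
 \cA=\pi_*(\F_p)_\cZ,\qquad \cB=\pi_*(\F_p)_{\cZ^G},\qquad \tau=1-\sigma .
\]
By Corollary~\ref{finite} and \eqref{fiber}, the stalks of $\cA$ are $\F_p$ on $\pi(\cZ^G)$ and $\F_p[G]$ on the rest of $\pi(\cZ)$.
For $(\rho,\bar\rho)=(\tau,\tau^{p-1})$ and for $(\rho,\bar\rho)=(\tau^{p-1},\tau)$ we get exact sequences
\[
 0\to\bar\rho\cA\to\cA\to\rho\cA\oplus\cB\to0,
 \qquad
 0\to\tau^{p-1}\cA\to(\F_p)_{\pi(\cZ)}\to\cB\to0 .
\]
The same sequences exist on $(\bar Y/G)_\et$, and their pullbacks map to the ones above.
For each of these sheaves let $C^i(-)$ be the cohomology of the cone of the comparison map on derived global sections.
By assumption $C^i(\cA)=0$, so
\[
 C^i(\rho\cA)\oplus C^i(\cB)\cong C^{i+1}(\bar\rho\cA).
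\]
All these groups vanish for large~$i$ by~$(*)$, hence for all~$i$ by descending induction.
The vanishing for $\cB$ is the claim about fixed loci, and the second sequence gives the claim about the image.

In general choose a normal subgroup $N$ of index~$p$ and use induction.
The image of $(\cZ,Z)$ is obtained by dividing first by~$N$ and then by~$G/N$.
For fixed loci, note that the image of $(\cZ^N,Z^N)$ modulo~$N$ is acyclic.
Its fixed pair under $G/N$ is the image of $(\cZ^G,Z^G)$, which has the same cohomology as $(\cZ^G,Z^G)$ by Corollary~\ref{finite}.

So all pairs $(\cZ^I,Z^I)$ are acyclic.
The intersection of the fixed loci of $I$ and~$I'$ is the fixed locus of $\langle I,I'\rangle$.
By the Mayer--Vietoris sequence and induction on the number of subgroups, finite unions of these pairs are acyclic.
It remains to pass to the image.
\end{proof}

\section{Pluri-nodal fibrations}

A \emph{semistable curve} is a flat projective morphism of finite presentation whose geometric fibers are connected nodal curves.
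A \emph{pluri-nodal fibration} is a tower of semistable curves
\[
 \bar Y=\bar Y_d\to\bar Y_{d-1}\to\dots\to\bar Y_0=\bar S
\]
together with open subsets $Y_i^\circ\subseteq\bar Y_i$.
We require that $\bar Y_i\to\bar Y_{i-1}$ be smooth over $Y_{i-1}^\circ$, and that $Y_i^\circ$ be obtained from the preimage of $Y_{i-1}^\circ$ by removing finitely many disjoint sections.
We allow $d=0$.

\begin{theorem}[de Jong]\label{dejong}
Let $R^+$ be finitely generated and $\bar X\to\bar S$ a dominant morphism of integral projective $R^+$-schemes.
Let $E/k(\bar X)$ be finite Galois and $\Sigma\subset E$ finite and Galois stable.
There are Galois alterations $(\bar Y,G)$ of~$\bar X$ and $(\bar S',\Gamma)$ of~$\bar S$, a homomorphism $G\to\Gamma$, and an equivariant morphism $h\colon\bar Y\to\bar S'$ over $\bar X\to\bar S$, such that $h$ is a pluri-nodal fibration with $Y_0^\circ\ne\varnothing$, $E\subseteq k(\bar Y)$, and every $g\in\Sigma$ defines a morphism $\bar Y\to\PP^1$.
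\end{theorem}

\begin{proof}
Choose an equivariant normal projective model of~$E$ over~$\bar X$ on which the elements of~$\Sigma$ define morphisms.
It maps to the normalization of~$\bar S$ in the algebraic closure of $k(\bar S)$ in~$E$, with geometrically irreducible generic fiber.
By \cite{dJ97}, Theorem~5.9, such an equivariant morphism becomes a pluri-nodal fibration after Galois alterations of source and target; in relative dimension zero we simply take the model itself as base.

The base $\bar S_1$ obtained in this way, with its group~$\Gamma_1$, need not be a Galois alteration of~$\bar S$.
Let $(\bar S',\Gamma)$ be a Galois alteration of~$\bar S$ that dominates~$\bar S_1$ and has a function field normal over~$k(\bar S)$.
Let $\Gamma'\subseteq\Gamma$ be the subgroup fixing $k(\bar S_1)^{\Gamma_1}$.
Now base change the fibration to~$\bar S'$ and replace its group by the fiber product with $\Gamma'$ over~$\Gamma_1$.
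\end{proof}

\begin{lemma}\label{curve}
Let $(K,K^+)$ be tamely closed of specialization characteristic~$p$, let $C$ be a semistable curve over~$K^+$, and let $E$ be a sheaf of $\Lambda$-modules on $C_\et$ supported on the closed fiber.
Then $H^i(C,E)=H^i(\Spa(C_K,K^+),\varphi^*E)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{models}(ii) the right hand side is the colimit of the groups $H^i(C',E)$ over the $C_K$-modifications $C'$ of~$C$.
Each $C'$ is a flat proper $K^+$-curve with generic fiber~$C_K$.
By the stable modification theorem (\cite{Tem10}, Theorem~1.5 and Corollaries~1.3 and~1.6) there are a finite Galois extension $L/K$, with group~$P$, and a $P$-equivariant semistable modification $D\to C'_{L^+}$ with generic fiber~$C_L$.

The geometric fibers of $b\colon D\to C_{L^+}$ are points or trees of projective lines.
Indeed, $C_{L^+}$ has reduced fibers, so it is integrally closed in its generic fiber, and $b$ has connected fibers.
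Moreover $b$ is an isomorphism at the generic points of the closed fiber.
Nodal curves being seminormal, we get $b_*\cO=\cO$ on the closed fiber.
The arithmetic genera agree, so $R^1b_*\cO=0$ there.

The group $P$ acts trivially on the specialization field of~$L$.
The quotient of a tree of projective lines by a finite group is again such a tree or a point, up to universal homeomorphism.
By proper base change on the closed fiber, $H^i(C,E)=H^i(D/P,E)$.
The scheme $D/P$ is separated and universally closed over~$C$ with generic fiber~$C_K$, so the center map factors through it.
We obtain maps
\[
 H^i(C,E)\to H^i(C',E)\to H^i(D/P,E)\to H^i(\Spa(C_K,K^+),\varphi^*E)
\]
in which the composite of the first two is bijective.
As $C'$ is arbitrary, the lemma follows.
\end{proof}

\begin{proposition}\label{nodal}
Let $h\colon\bar Y\to\bar S$ be a pluri-nodal fibration, $S\to\bar S$ a morphism and $Y=\bar Y\times_{\bar S}S$.
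For every sheaf $E$ of $\Lambda$-modules on $\bar Y_\et$ supported on $V(p)$, the base change map
\[
 \varphi^*Rh_*E\longrightarrow Rh_*\varphi^*E
\]
for $\Spa(Y,\bar Y)\to\Spa(S,\bar S)$ is an isomorphism.
In particular, if $(S,\bar S)$ is given by a tamely closed field, every pair $(\tube Z,Z)$ is acyclic.
\end{proposition}

\begin{proof}
The assertion extends to bounded below complexes and is stable under composition, so we may assume that $h$ is a semistable curve.
Both sides vanish outside the $p$-locus.
At an algebraic tame point of the $p$-locus we compute the stalks by proper base change for schemes and by Proposition~\ref{models}(i) and~(iii).
The map becomes that of Lemma~\ref{curve} for the restriction of $E$ to the closed fiber.
\end{proof}

\section{The finiteness theorem for proper morphisms}\label{sectProper}

Let $f\colon X\to S$ be a proper morphism of $R^+$-schemes.
We call a $p$-sheaf $\cF$ on $\cX=\Spa(X,R^+)$ \emph{good} if for all~$i$
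\begin{enumerate}[(a)]
\item $R^if_*\cF$ is constructible, and
\item $(R^if_*\cF)_\xi\to H^i(\cX_\xi,\cF)$ is bijective for every tame point $\xi$ of $\Spa(S,R^+)$, algebraic or not.
\end{enumerate}
By Lemma~\ref{abelian} and the spectral sequence of a resolution, the good sheaves form a saturated class.

\subsection{Standard sheaves}\label{standard}

Let $h\colon\bar Y\to\bar S'$ and $G\to\Gamma$, $g\mapsto\bar g$, be as in Theorem~\ref{dejong}.
Let $S'\subseteq\bar S'$ be a stable open on which $\Gamma$ acts freely, and put $S=S'/\Gamma$ and $Y=h^{-1}(S')$.
We fix a $p$-group $H\subseteq G$ and a standard sheaf $\Lambda_{T,H}$, and consider
\[
 f\colon X=Y/H\longrightarrow S .
\]

We first separate the action of~$H$ from the action on the base.
Put $\widetilde Y=\Gamma\times\bar Y$ and $\widetilde T=\Gamma\times T$.
The map $(\gamma,y)\mapsto\gamma h(y)$ makes $\widetilde Y$ a disjoint union of pluri-nodal fibrations over~$\bar S'$.
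It is equivariant for the action
\[
 (g,\gamma')(\gamma,y)=(\gamma'\gamma\bar g^{-1},gy)
\]
of $H\times\Gamma$, where $H$ acts trivially on~$\bar S'$.
Over $S'$ we have $\widetilde Y=Y\times_SS'$ with the product action.

For a $p$-group $Q\subseteq\Gamma$ put $P=H\times Q$ and consider the projective morphism
\[
 \bar f_Q\colon\bar X_Q=\widetilde Y/P\longrightarrow\bar S'/Q .
\]
Over $S'/Q$ it is the base change of~$f$.
Let $\cI$ be the set of subgroups of~$P$ that map onto~$H$, and let $Z_Q\subseteq\bar X_Q$ be the image of $\bigcup_{I\in\cI}\widetilde T^I$.

Let $\eta$ be a tame point of $\Spa(X\times_SS'/Q,R^+)$.
The points of $\widetilde Y_\eta$ form a $P$-set $P/I$, and the points of $Y_\eta$ form its quotient by~$Q$.
Hence
\begin{equation}\label{onto}
 Y_\eta\text{ is connected}\iff I\in\cI .
\end{equation}
The specialization field of~$\eta$ is separably closed, so $I$ lies in the inertia group of the center of the corresponding point of~$\widetilde Y_\eta$.
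Thus every $\eta$ at which $\Lambda_{T,H}$ is nonzero is centered in~$Z_Q$, and we have a surjection
\[
 \varphi^*\Lambda_{Z_Q}\longrightarrow\Lambda_{T,H}.
\]
It is far from being an isomorphism in general.
The key point is that it is one on the cohomology of the fibers with wild inertia~$Q$.

\begin{proposition}\label{key}
Let $\xi$ be a tame point in the $p$-locus of $\Spa(S'/Q,R^+)$ such that $S'_\xi$ is connected.
Let $s$ be the point of $\bar S'/Q$ with values in the specialization field of~$\xi$.
For every closed subset $B$ of the fiber $(\bar X_Q)_s$ the map
\[
 H^i(B\cap(Z_Q)_s,\Lambda)\longrightarrow H^i(\cX_\xi,(\Lambda_{T,H})_{\tube B})
\]
is an isomorphism.
\end{proposition}

\begin{proof}
We have $S'_\xi=\Spec L$ for a Galois extension $L/K$ with group~$Q$, and $L$ is tamely closed.
The $p$-group $P$ acts on $\widetilde Y_L\to\widetilde Y_{L^+}$.
Condition $(*)$ holds by Proposition~\ref{models}(iv) and proper base change, because the fibers of a flat proper $K^+$-scheme all have the same dimension.

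The map $\widetilde Y_L/P\to X_K$ is a universal homeomorphism.
The specialization field of~$L$ is purely inseparable over that of~$K$, so $Q$ fixes the center of~$L^+$ as a geometric point of~$\bar S'$.
It is therefore the only geometric point above~$s$.
Hence the closed fiber of $\widetilde Y_{L^+}/P$ maps to $(\bar X_Q)_s$ by a universal homeomorphism.

Let $Z$ be the set of points of the closed fiber of $\widetilde Y_{L^+}$ that lie over $B$ and over~$\widetilde T$.
The pair $(\tube Z,Z)$ is acyclic by Proposition~\ref{nodal}, and we apply Proposition~\ref{smith} to it.
The image of $\bigcup_{I\in\cI}Z^I$ is $B\cap(Z_Q)_s$.
By \eqref{fiber} and \eqref{onto}, the restriction of $(\Lambda_{T,H})_{\tube B}$ to the tame site of $\cX_\xi$ is the constant sheaf on the image of $\bigcup_{I\in\cI}\tube Z^I$.
\end{proof}

\begin{corollary}\label{standardgood}
The sheaf $\Lambda_{T,H}$ is good for $f\colon Y/H\to S$.
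\end{corollary}

\begin{proof}
Since $S'/Q\to S$ is étale, the surjection above induces a map
\[
 \alpha_Q\colon\varphi^*R^i\bar f_{Q*}\Lambda_{Z_Q}\longrightarrow(R^if_*\Lambda_{T,H})|_{\Spa(S'/Q,R^+)} .
\]
Its source is constructible by the finiteness theorem for proper morphisms of schemes.
Let $\xi\in W_Q$ lie in the $p$-locus and consider
\[
 H^i((Z_Q)_s,\Lambda)\xrightarrow{\ \alpha_{Q,\xi}\ }(R^if_*\Lambda_{T,H})_\xi\longrightarrow H^i(\cX_\xi,\Lambda_{T,H}).
\]
The composite is bijective by Proposition~\ref{key}, for $B$ the whole fiber, and Proposition~\ref{models}(iii).
The map $\alpha_{Q,\xi}$ does not change if we replace $\xi$ by the associated algebraic point, which also lies in~$W_Q$.
For that point the second map is bijective by Proposition~\ref{models}(i).
So $\alpha_{Q,\xi}$ is bijective, and then the second map is bijective for $\xi$ itself.

Every tame point in the $p$-locus of $\Spa(S,R^+)$ lifts to a point of some~$W_Q$; take for $Q$ the image of the Galois group of~$K$.
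Outside the $p$-locus all groups vanish.
This proves~(b).
It also shows that $\alpha_Q\otimes\Lambda_{W_Q}$ is an isomorphism, so (a) follows from Lemma~\ref{criterion}.
\end{proof}

\subsection{The general case}\label{general}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Proposition~\ref{models}(i), condition (b) implies that $R^if_*\cF$ commutes with every base change.
The scheme $X$ and the sheaf $\cF$ descend to a pair of finitely generated subrings.
So it suffices to show that every constructible $p$-sheaf is good when $R^+$ and $R$ are finitely generated.
We use induction on $\dim X$ and put $S=\Spec R$.

By induction, constructible $p$-sheaves supported on a closed subscheme of smaller dimension are good.
We may therefore replace $\cF$ by $j_!(\cF|_U)$ for an arbitrarily small dense open $j\colon U\to X$.
Treating the components separately, we may assume that $X$ and $S$ are integral and $f$ is dominant.
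By Chow's lemma there is a morphism $\bar X\to\bar S$ of integral projective $R^+$-schemes, with $S$ open in~$\bar S$, such that $\bar X_S$ is a modification of~$X$.

Apply Theorem~\ref{dejong} to the data $E,\Sigma$ of Proposition~\ref{devissage}.
Choose a dense affine open $S^\circ\subseteq S$ with preimage $S'\subseteq Y_0^\circ$ in~$\bar S'$, such that $\Gamma$ acts freely on~$S'$ and $S'/\Gamma\to S^\circ$ is a universal homeomorphism.
Take $U$ over $S^\circ$ and small enough for Proposition~\ref{devissage}.
It remains to show that the sheaves $j_!((\pi_{H*}\Lambda_{T,H})|_U)$ are good.
By Proposition~\ref{models}(i) their higher direct images vanish outside $\Spa(S^\circ,R^+)$, so we may assume $S=S^\circ$.

The morphism $b\colon Y/H\to X$ is proper, and finite over~$U$.
Let $\cG\subseteq\Lambda_{T,H}$ be the extension by zero from $b^{-1}(U)$.
The sheaf $\Lambda_{T,H}$ is good for $fb$ by Corollary~\ref{standardgood} and Lemma~\ref{site}(iv).
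The quotient $\Lambda_{T,H}/\cG$ is good by induction.
Hence $\cG$ is good for~$fb$.
By Proposition~\ref{models}(i) and Corollary~\ref{finite} we have
\[
 Rb_*\cG=j_!((\pi_{H*}\Lambda_{T,H})|_U),
\]
and this remains true after any base change.
So the right hand side is good for~$f$.
\end{proof}

\begin{corollary}
Let $X$ be proper and of finite presentation over a ring~$R$, and let $F$ be a constructible sheaf of $\Lambda$-modules on~$X_\et$.
For each $i$ the order of $H^i(\Spa(X_K,K^+)_t,F)$ is bounded, independently of the homomorphism $R\to K$ and of the tamely closed field $(K,K^+)$ of specialization characteristic~$p$.
\end{corollary}

\begin{proof}
By Example~\ref{etale}, Proposition~\ref{models}(iii) and Theorem~\ref{thmA}, these groups are stalks of one constructible sheaf on $\Spa(R,\Z)$.
\end{proof}

\section{Purity}

In this section $k$ is a perfect field and $k^+\subseteq k$ a subring.
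To a $k$-scheme $Y$ of finite type we attach the space $\Spa(Y,k^+)$, and we write $\F$ for the constant sheaf $\F_p$ on its $p$-locus.
An open immersion $u\colon U\to Y$ is \emph{pure} if $\F\to Ru_*\F$ is an isomorphism.
Pure immersions are stable under composition and étale base change.
If $U\subseteq U'\subseteq Y$ and $U$ is pure in~$Y$, then so is~$U'$.

Let $(A,A^+)$ be the localization at a tame point of~$Y$.
The stalk of $Ru_*\cF$ is the cohomology of $\Spa(U_A,A^+)$.
By Proposition~\ref{models}(iii) it depends only on the restriction of~$\cF$ to the tube of the closed point of $\Spec A^+$.
A sheaf pulled back along a center map is constant on this tube.
So for pure~$u$ we have
\begin{equation}\label{pureE}
 \varphi^*E=Ru_*u^*\varphi^*E
\end{equation}
whenever $Y$ maps to a proper $k^+$-scheme and $E$ is a bounded below complex of $\Lambda$-modules on this scheme, supported on~$V(p)$.

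\begin{lemma}\label{line}
For every $k$-scheme $S$ of finite type, $\A^1_S\subseteq\PP^1_S$ is pure.
\end{lemma}

\begin{proof}
The cone of $\F\to Ru_*\F$ is supported on the section at infinity.
By Proposition~\ref{nodal} its direct image on~$S$ is the cone $\cQ_S$ of $\F\to Rq_*\F$, where $q\colon\A^1_S\to S$.
We show $\cQ_S=0$ by induction on $\dim S$.

Let $b\colon S'\to S$ be proper and an isomorphism outside a closed subscheme~$Z$, where $Z$ and $Z'=b^{-1}(Z)$ have smaller dimension than~$S$.
By Proposition~\ref{models}(i), applied over $S$ and over~$\A^1_S$, the maps $\cQ_S\to Rb_*\cQ_{S'}$ and $\cQ_Z\to Rb_*\cQ_{Z'}$ have the same cone.
Hence $\cQ_S=Rb_*\cQ_{S'}$.
In particular we only need to treat integral~$S$.

Suppose that $\cH^i(\cQ_S)\ne0$, with $i$ minimal among all integral schemes of this dimension.
Then $\cH^i(\cQ_S)=b_*\cH^i(\cQ_{S'})$ for every modification~$S'$.
Let $c$ be a nonzero section over an affinoid étale space~$\cU$.
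Its supports on the tame sites of the spaces $\cU\times_SS'$ are nonempty closed sets that map to each other.
By compactness there is a compatible family of points in them.
Choose compatible tame closures of the residue fields and let $(B,B^+)$ be the colimit of the localizations.
By Lemma~\ref{site}(iii), $c$ gives a nonzero class in the reduced cohomology of $\Spa(\A^1_B,B^+)$ with values in~$\F$.

The colimit of the local rings of the modifications is a valuation ring, and $B$ is local and ind-étale over it.
So $B$ is a valuation ring, and $B^+$ is a strictly henselian valuation ring of residue characteristic~$p$.
By Proposition~\ref{models}(ii) and proper base change,
\[
 H^i(\Spa(\A^1_B,B^+),\F)=\colim_YH^i(Y,\F_p),
\]
where $Y$ runs through the $\A^1_B$-modifications of $\Spec B^+$.
Each $Y$ is integral, and its closed fiber is proper of dimension at most one over a separably closed field of characteristic~$p$.
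So $H^0(Y,\F_p)=\F_p$ and $H^i(Y,\F_p)=0$ for $i\ge2$.

Finally let $Y'\to Y$ be a $\Z/p$-torsor, and let $L$ be the fraction field of~$B$.
The map $\A^1_L\to Y$ extends to~$\PP^1_L$, and the point $0$ extends to a $B^+$-point of~$Y$.
Hence the torsor is trivial on~$\A^1_L$, and by normality on~$\A^1_B$.
The schematic image of a lift $\A^1_B\to Y'$ is a modification on which it splits.
So the reduced cohomology vanishes, a contradiction.
\end{proof}

In the next proof we follow \cite{Del77} in detecting a complex with finite support by its direct image.

\begin{proposition}\label{purity}
Let $\bar Y\to\bar S$ be a pluri-nodal fibration of proper $k^+$-schemes and $S$ a $k$-scheme of finite type with a $k^+$-morphism to~$Y_0^\circ$.
Denote the base changes to~$S$ by $Y_i^\circ\subseteq Y_i$.
Then $Y_d^\circ$ is pure in~$Y_d$.
If $S$ is smooth over~$k$, every dense open subset of $Y_d^\circ$ is pure in~$Y_d$.
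\end{proposition}

\begin{proof}
We use induction on~$d$, for all $S$ at once.
Let $h\colon Y_d\to Y_{d-1}$ be the last curve.
The inclusion of $Y_d^\circ$ into $h^{-1}(Y_{d-1}^\circ)$ is pure, because Zariski locally it is an étale base change of the one in Lemma~\ref{line}.

Consider $u\colon h^{-1}(Y_{d-1}^\circ)\to Y_d$.
On the smooth locus of~$h$ it is Zariski locally an étale base change of $\A^1\times Y_{d-1}^\circ\subseteq\A^1\times Y_{d-1}$.
This inclusion is pure by the induction hypothesis for~$\A^1_S$.
So the cone of $\F\to Ru_*\F$ is supported on the nonsmooth locus of~$h$, which is finite over~$Y_{d-1}$.
By Corollary~\ref{finite} it vanishes if its direct image under~$h$ does.
This direct image is the cone of
\[
 Rh_*\F\longrightarrow Ru'_*u'^*Rh_*\F,\qquad u'\colon Y_{d-1}^\circ\to Y_{d-1}.
\]
By Proposition~\ref{nodal} the complex $Rh_*\F$ has the form $\varphi^*E$, so the map is an isomorphism by~\eqref{pureE}.

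If $S$ is smooth, then so is~$Y_d^\circ$.
As $k$ is perfect, a dense open subset is obtained by successively removing smooth closed subschemes of positive codimension.
Each of them is locally contained in the zero set of an étale coordinate, so each step is pure by Lemma~\ref{line}.
\end{proof}

We return to the situation of Section~\ref{standard}.
Assume that $S'\subseteq Y_0^\circ$ and that we are given compatible maps $R^+\to k^+$ and $\Spec k\to S$, the second one dominant.
Let $V\subseteq Y\cap Y_d^\circ$ be a dense $H$-stable open on which $H$ acts freely.

\begin{corollary}\label{wildpurity}
For $v\colon(V/H)_k\to(Y/H)_k$ we have $\Lambda_{T,H}=Rv_*v^*\Lambda_{T,H}$.
\end{corollary}

\begin{proof}
We may replace $(Y/H)_k$ by~$Y_k/H$.
Let $\eta$ be a tame point with localization $(A_0,A_0^+)$.
If $\Lambda_{T,H}$ vanishes at~$\eta$, it vanishes on a neighborhood and there is nothing to prove.
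Otherwise there is a single point of~$Y_k$ above~$\eta$.
Its localization $(A,A^+)$ carries an action of~$H$ with invariants $(A_0,A_0^+)$, and $H$ acts trivially on the residue field of~$A^+$.

We apply Section~\ref{sectSmith} to $V_A\to\Spec A^+$.
To check $(*)$, note that the residue fields of the schemes $V_A/H'$ have transcendence degree at most~$d$ over~$k$.
Every point in the closed fiber of a modification is the center of a valuation of one of these fields, and this valuation extends the valuation ring $k\cap A^+$ of~$k$.
By Abhyankar's inequality the closed fibers have dimension at most~$d$, so Proposition~\ref{models}(iv) applies.

Let $z$ be the closed point of $\Spec A^+$.
The scheme $Y_k$ is a pluri-nodal fibration over the étale $k$-scheme~$S'_k$, so $(\tube z,z)$ is acyclic by Proposition~\ref{purity}.
By Proposition~\ref{smith} for $\cI=\{H\}$, the image of $\tube z^H$ in $\Spa(V_A/H,A_0^+)$ has the cohomology of a point.
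By \eqref{fiber} and Proposition~\ref{models}(iii), this cohomology is the stalk of $Rv_*v^*\Lambda_{T,H}$ at~$\eta$.
\end{proof}

\section{The finiteness theorem over a field}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Lemma~\ref{site}(iv) we may assume that $k$ is perfect.
We use induction on $\dim X$.
By Nagata's compactification theorem and Theorem~\ref{thmA}, we may assume that $f$ is a dense open immersion into a proper $k$-scheme~$X'$.

It suffices to find a dense open $u\colon U\to X$ such that all $R^i(fu)_*u^*\cF$ are constructible.
Indeed, the cone of $\cF\to Ru_*u^*\cF$ then has constructible cohomology sheaves supported in smaller dimension, and the induction hypothesis applies to them.
To find $U$ we may assume that $X'$ is integral.

The data descend to a flat, proper, integral scheme over a finitely generated subring $R\subseteq k$ and to a finitely generated subring $R^+\subseteq k^+\cap R$.
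There we carry out the construction of Section~\ref{general}, taking $U$ so small that its preimage $V$ lies in~$Y_d^\circ$.
Since $k$ is perfect, $\Spec k\to\Spec R$ lifts to $S'/\Gamma$.
We base change everything to~$k$.

The sheaves on $U_k$ whose higher direct images on~$X'$ are constructible form a saturated class.
So it is enough to treat the pullbacks of the sheaves $(\pi_{H*}\Lambda_{T,H})|_U$.
By Corollaries~\ref{finite} and~\ref{wildpurity} their derived direct image on~$X'$ is
\[
 Rb_*Rv_*v^*\Lambda_{T,H}=Rb_*\Lambda_{T,H},
\]
where $b\colon(Y/H)_k\to X'$ is proper.
Its cohomology sheaves are constructible by Theorem~\ref{thmA}.
\end{proof}

\begin{proposition}\label{nearby}
Let $(k,k^+)$ be perfect and tamely closed of specialization characteristic~$p$, and let $C$ be a projective $k^+$-scheme.
For every constructible $p$-sheaf $\cF$ on $\Spa(C_k,k^+)$, the sheaves $R^i\varphi_*\cF$ on~$C_\et$ have constructible restriction to the closed fiber.
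\end{proposition}

\begin{proof}
The sheaves with this property form a saturated class.
We use induction on $\dim C_k$.
As before we may assume that $C$ is integral and flat, and replace $\cF$ by its extension by zero from a small dense open.
Then $C$ descends to a flat, projective, integral scheme $\bar X$ over $\bar S=\Spec R^+$, for a finitely generated subring $R^+\subseteq k^+$.
After enlarging~$R^+$, the sheaf $\cF$ descends over a dense open of~$\bar S$.

We carry out the construction of Section~\ref{general} and are reduced to the pullback of a sheaf $Rb_*\cG$ with $\cG\subseteq\Lambda_{T,H}$.
The valued field $(k,k^+)$ is a tame point of $\Spa(S'/\Gamma,R^+)$ and lifts to a point $\xi$ of some~$W_Q$.
The scheme
\[
 C'=\bar X_Q\times_{\bar S'/Q}\Spec k^+
\]
is projective over~$C$ and has generic fiber $(Y/H)_k$.
By the finiteness and base change theorems for $C'\to C$, it suffices to prove the assertion for $\cG$ on~$C'$.
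It holds for $\Lambda_{T,H}/\cG$ by induction.
For $\Lambda_{T,H}$ consider the map $\Lambda_{Z_Q}\to R\varphi_*\Lambda_{T,H}$.
By Proposition~\ref{models}(iii) and Proposition~\ref{key}, with $B$ a point, it is an isomorphism at all closed points of the closed fiber of~$C'$.
Hence it is an isomorphism on this fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Replace $(k,k^+)$ by its tame closure.
The tame inertia group has order prime to~$p$.
So the sheaf in question, pulled back to the new closed fiber, is the subsheaf of invariants of the corresponding sheaf over the tame closure.
Subsheaves of constructible sheaves on a variety are constructible, and constructibility can be checked over the separable closure.
We may thus assume that $k$ is tamely closed, and by Lemma~\ref{site}(iv) that it is perfect.

The statement is local on~$S$, so let $S$ be open in a projective $k^+$-scheme~$C$, and let $f\colon X\to C_k$ be the induced map.
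By Proposition~\ref{models}(iii) we may replace $F$ by its restriction $\cF$ to the $p$-locus of $\Spa(X,k^+)$, which is constructible by Example~\ref{etale}.
The sheaves of the theorem are then the restrictions to the closed fiber of~$S$ of the cohomology sheaves of $R\varphi_*Rf_*\cF$.
They are constructible by Theorem~\ref{thmB} and Proposition~\ref{nearby}.
\end{proof}

\begin{remark}
The proofs depend on the fact that the coefficients and the wild inertia groups belong to the same prime, since Smith theory controls only the mod~$p$ cohomology of the fixed loci of a $p$-group.
We make no claim about finitely presented sheaves on $\cX_T$ with other torsion.
Analytic adic spaces are not treated either.
Finally, we have proved Theorem~\ref{thmB} only over a field; a version over quasi-excellent bases, in the generality of Gabber's finiteness theorem \cite{ILO14}, would require further arguments.
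\end{remark}

\end{document}
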